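# Sums of squares with few terms: unconditional limits on exploiting term sparsity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask how much the cost of a sum-of-squares (SOS) relaxation can be reduced when the input has few terms. We prove that deciding whether a polynomial is SOS is EXPTIME-hard, even when its numbers of terms and variables are bounded by an absolute constant. For polynomials of fixed degree $2d$ with $n$ variables and $O(n)$ terms, every algorithm needs time $n^{d-O(1)}$. For suitable supports of this size, every semidefinite description of the SOS cone has order $\Omega(n^{d-5})$, whereas the dense Gram matrix has order $\Theta(n^d)$. The time bound also holds for the $d$-th moment relaxation of sparse quartic constraints on a box or on the Boolean cube. None of these bounds uses an unproved hypothesis.

## 1. Introduction

The $d$-th relaxation in the moment-SOS hierarchy [Las] for a polynomial optimization problem (POP) in $n$ variables is a semidefinite program (SDP) of order $\binom{n+d}{d}$. Most POPs are described by far fewer terms than this. We show that in the worst case essentially the whole dense cost has to be paid, whatever method is used.

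### Background

The Newton polytope method [Rez] discards monomials that cannot occur in an SOS decomposition. The TSSOS hierarchy of Wang, Magron and Lasserre [WML1] splits the remaining monomials into blocks, and recovers the dense bound after finitely many enlargements of the blocks. In their experiments the first and cheapest step already gave the dense bound. Later variants use overlapping blocks [WML2] or symmetry as well [BS]. This raises the question whether the cost of an exact method can be bounded in terms of the number of terms.

In one variable there is a positive result. Averkov and Scheiderer [AS] showed that nonnegativity of a polynomial with $2k+1$ terms on $\mathbb R_+$ is certified by blocks of size $k+1$, and they asked for multivariate analogues. For the full support, the Gram matrix has optimal size [Av], and weak membership in the SOS cone takes time polynomial in the dense encoding [GMV]. For Boolean problems, lower bounds are known on the size of SOS proofs [LN] and of general SDP relaxations [LRS]. They do not bound the time needed to compute the value of a relaxation.

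The closest precedents for our time bounds concern combinatorial hierarchies. Berkholz proved unconditional $n^{\Omega(k)}$ bounds for $k$-consistency and resolution width [Be1, Be2], and the analogue for Weisfeiler–Leman equivalence appeared recently [OA]. As in [Be1, Be2], we simulate a game and invoke the time hierarchy theorem. We know of no earlier result of this kind for sums of squares.

### Contributions

- In Sections 3 and 4 we show that the SOS condition for one sparse polynomial can simulate a semidefinite program much larger than that polynomial (Theorem 4.2). The basic device is a sum of three weighted squares which imposes a whole family of linear equations on moments.

- In Section 5 we prove that **testing whether a polynomial with a bounded number of terms is SOS is EXPTIME-hard** (Theorem 5.1). In fixed degree $2d$, with $O(n)$ terms, the test needs time $n^{d-O(1)}$. With unary exponents and a numerical tolerance it is EXPTIME-complete. Nonnegativity can be tested in PSPACE, by repeated squaring and [Ca]. So, unless PSPACE = EXPTIME, the SOS relaxation of a sparse problem is strictly harder than the problem it relaxes.

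- In Section 6 we prove EXPTIME-hardness and the bound $n^{d-O(1)}$ for the $d$-th relaxation of constrained POPs of degree four, including Boolean ones (Theorem 6.1).

- In Section 7 we turn to size. Some supports with $O(n)$ elements admit no SDP formulation of order $o(n^{d-5})$ (Theorem 7.1). Some SOS polynomials with $O(n^2)$ terms need a block of $\Omega(n^{d-4})$ monomials in every block decomposition, overlapping or not. No function of the number of terms bounds the necessary block size (Theorem 7.3).

## 2. Notation and Preliminaries

### 2.1. SOS polynomials

For a polynomial $f$, we write $|f|$ for its number of terms, $\|f\|_1$ for the $\ell_1$-norm of its coefficients, and $\mathrm{New}(f)$ for its Newton polytope. If $f=\sum_i q_i^2$, every $q_i$ is supported in $\mathscr B=\frac12\mathrm{New}(f)\cap\mathbb N^n$ [Rez]. The cone of SOS polynomials supported in $\mathscr A$ is $\Sigma(\mathscr A)$. The set of exponents of degree at most $2d$ is $\mathbb N^n_{2d}$.

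A linear functional $L$ on the polynomials of degree at most $2d$ is *positive* if $L(q^2)\ge0$ whenever $\deg q\le d$. It defines a seminorm $\|q\|_L=L(q^2)^{1/2}$. Since the SOS cone is closed, $f$ is SOS if and only if $L(f)\ge0$ for every positive $L$.

We use two classical facts.

**(H)** If $|\alpha|\le e$, then $1-|\alpha|/e+\sum_i(\alpha_i/e)x_i^{2e}-x^{2\alpha}$ is SOS [Hu]. Put $\omega_e(x_I)=1+\sum_{i\in I}x_i^{2e}$. Then $\omega_e(x_I)-m^2$ is SOS for every monomial $m$ of degree at most $e$ in $x_I=(x_i)_{i\in I}$.

**(Q)** A nonnegative bivariate polynomial of degree at most two in one of its variables is SOS [CLR].

### 2.2. Complexity

Polynomials are given as lists of terms, with binary integers unless stated otherwise. Algorithms are deterministic multitape Turing machines, and hardness refers to polynomial-time reductions. By the time hierarchy theorem, $\mathrm{DTIME}(N^K)\ne\mathrm{DTIME}(N^{K-1})$ for $K\ge2$ [HS], and so EXPTIME-hard problems are not in P. Alternating space $O(S)$ equals deterministic time $2^{O(S)}$ for $S\ge\log N$ [CKS].

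## 3. Encoding moment constraints in a sparse polynomial

**Definition 3.1.** A *moment system* in $x=(x_1,\dots,x_n)$ consists of

- integers $R,e\ge1$;
- *equations* $g_l\in\mathbb Z[x]$ of degree at most 3;
- *pairs* $(h_j,I_j)$, where $h_j\in\mathbb Z[x]$ has degree at most 2 and $I_j$ is a set of variables.

Put $Z=\{x\in[-R,R]^n: g_l(x)=0\text{ for all }l\}$ and $E=\sum_jh_j\,\mathbb R[x_{I_j}]$. A *solution* is a finitely supported probability measure on $Z$ that annihilates $E$.

Let $D=2e+2$. With new variables $\bar x_i$, $v_j$ and $t$, define the *penalty* $\Pi=\Pi_0+\sum_{j\ge1}\Pi_j$ by

$$\Pi_0=\sum_lg_l^2+\sum_ix_i^{2D-2}(x_i^2+\bar x_i^2-R^2)^2,$$

$$\Pi_j=(v_j-1)^2+\omega_e(x_{I_j})\,(v_jt)^2+\omega_{2e}(x_{I_j})\,(v_jt^2-h_j)^2 .$$

The penalty is SOS and has degree at most $2D+2=4e+6$. Its number of terms is
$$O\Big(n+\sum_l|g_l|^2+\sum_j(|I_j|+1)(|h_j|+1)^2\Big).$$
We extend each point of $Z$ by $\bar x_i=\sqrt{R^2-x_i^2}$, so that $\Pi_0$ vanishes on $Z$.

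A real zero of $\Pi_j$ satisfies $h_j=0$. The next lemma shows that an SOS decomposition can only use the much weaker condition that $E$ is annihilated. Let $\Phi$ be the $\mathbb R[x,\bar x]$-linear map given by

$$1,\ v_j,\ v_jv_{j'}\mapsto1,\qquad v_jt^2\mapsto h_j,\qquad v_jv_{j'}t^4\mapsto h_jh_{j'},$$

which sends all other monomials in $(v,t)$ to 0. Put $\bar h=\max(1,|h_1|,|h_2|,\dots)$.

**Lemma 3.2.** *Let $f=F+M\Pi$ with $F\in\mathbb R[x]$ and $M>0$. Let $\nu$ be a finitely supported signed measure on $Z$ that annihilates $E$. Then $\int\Phi(f)\,d\nu=\int F\,d\nu$. For every $q$ supported in $\frac12\mathrm{New}(f)$ there is $\tilde q\in\mathbb R[x,\bar x]$ with*
$$\deg\tilde q\le\deg q,\qquad|\tilde q|\le\bar h|q|,\qquad\int\Phi(q^2)\,d\nu=\int\tilde q^2\,d\nu .$$
*In particular, if $f$ is SOS, then $\int F\,d\mu\ge0$ for every solution $\mu$.*

*Proof.* Direct substitution gives $\Phi(\Pi_j)=0$ for $j\ge1$, which proves the first claim.

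Since $f$ has degree at most two in $v$, the polynomial $q$ is affine in $v$. The terms of $f$ free of $v$ span a face of $\mathrm{New}(f)$, and they do not contain $t$. The terms divisible by $v_j^2$ also span a face, and their sum is $Mv_j^2\big(1+t^2\omega_e(x_{I_j})+t^4\omega_{2e}(x_{I_j})\big)$. Hence
$$q=q_0(x,\bar x)+\sum_jv_j(c_j+ta_j+t^2b_j),\qquad c_j\in\mathbb R,\quad a_j,b_j\in\mathbb R[x_{I_j}].$$
Put $c=\sum_jc_j$, $b=\sum_jh_jb_j\in E$ and $\tilde q=q_0+c+b$. Then
$$\Phi(q^2)=q_0^2+2q_0(c+b)+c^2+b^2=\tilde q^2-2cb,$$
and $\nu$ annihilates $cb$. ∎

**Example.** The polynomial $\frac1{10}-x^2+x^4+M\big((v-1)^2+v^2t^2+(vt^2-x)^2\big)$ is positive for large $M$. It is SOS for no $M$, as the same argument shows with the uniform measure on $x=\pm1/\sqrt2$.

We now prove a quantitative converse. For $0<\delta\le1$, let $\mathcal L_\delta$ be the set of positive functionals in degree $2D+2$ with $L(1)=1$ and $L(\Pi)\le\delta$. Let $\kappa\ge2$ bound $n$, $R$, $e$, the numbers of equations and pairs, and the bit lengths of the coefficients.

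A quantity depending on $L\in\mathcal L_\delta$ is *negligible* if its absolute value is at most $2^{\kappa^c}\delta^{1/\kappa^c}$ for an absolute constant $c$. We write $a\approx b$ if $a-b$ is negligible. Whenever we use this notation, the polynomials involved have $\ell_1$-norm $2^{\kappa^{O(1)}}$ and the sums have $2^{\kappa^{O(1)}}$ terms. We call $g\in\mathbb R[x]$ *null* if $\deg g\le D-1$ and $L(g^2)\approx0$. Every equation $g_l$ is null.

**Lemma 3.3.**

(a) *For every positive $L$ and every monomial $m$ in $x$ of degree at most $D$, we have $L(m^2)\le(2R^2+2)^DL(1)+2L(\Pi)$.*

(b) *If $g$ is null, $q\in\mathbb R[x]$ and $\deg(gq)\le2D-1$, then $L(gq)\approx0$.*

(c) *If $q\in\mathbb R[x_{I_j}]$ has degree at most $2e$, then $L(h_jq)\approx0$.*

*Proof.* (a) With $s=x_i^2+\bar x_i^2-R^2$, the polynomial $s^2+R^2+1-x_i^2=s^2-s+1+\bar x_i^2$ is SOS. Multiplying it by $x_i^{2D-2}$ gives
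$$L(x_i^{2D})\le L(\Pi)+(R^2+1)L(x_i^{2D-2}).$$
The univariate polynomial $x_i^{2D}+(2R^2+2)^D-(2R^2+2)x_i^{2D-2}$ is nonnegative, hence SOS. This gives the bound for $m=x_i^D$, and (H) extends it to all $m$.

(b) Let $D'=D-\deg g$, and let $m$ be a monomial of degree less than $D'$. For $0<\tau\le1$, (H) applied to $\tau x$ shows that $\tau^{2-2D'}+\tau^2\sum_ix_i^{2D'}-m^2$ is SOS. Thus
$$\|gm\|_L^2\le\tau^{2-2D'}L(g^2)+\tau^2\sum_i\|gx_i^{D'}\|_L^2 .$$
The last sum is bounded by (a). Take $\tau^{2D'}$ to be the minimum of 1 and the negligible upper bound for $L(g^2)$. Then $\|gm\|_L\approx0$. Every monomial of $q$ factors as $mm'$ with $\deg m<D'$ and $\deg m'\le D$, so Cauchy–Schwarz and (a) finish the proof.

(c) Drop the index $j$. Let $m=m'm''$ be a monomial in $x_I$ with $\deg m',\deg m''\le e$. By (H), each of
$$v-1,\qquad vtm',\qquad vtm'',\qquad(vt^2-h)m$$
has seminorm at most $\sqrt\delta$. Now
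$$hm=(h-vt^2)m+(1-v)\cdot vt^2m+(vtm')(vtm''),$$
and $\|vt^2m\|_L\le\|hm\|_L+\sqrt\delta$ is bounded by (a). Apply Cauchy–Schwarz to each summand. ∎

**Corollary 3.4.**

(a) *If $\mathcal L_\delta$ is empty, then $\Pi-\delta$ is SOS.*

(b) *Let $F\in\mathbb R[x]$ have degree at most two. If, for some $\delta>0$, we have $L(F)\ge0$ for all $L\in\mathcal L_\delta$, then $F+M\Pi$ is SOS for all large $M$.*

*Proof.* A positive $L$ is either a positive multiple of a member of $\mathcal L_\delta$, or it satisfies $L(\Pi)\ge\delta L(1)$. This proves (a). In the second case, Lemma 3.3(a) bounds $|L(F)|$ by a constant times $L(\Pi)$, which proves (b). ∎

## 4. A simulation theorem

Let $\ell\ge2$ and $\Lambda=\{0,\dots,\ell-1\}$.

**Definition 4.1.** A *marginal program* with $k$ *registers* and $p$ *modes* has one unknown positive semidefinite $p\times p$ matrix $Y(a)$ for each $a\in\Lambda^k$. It has three kinds of constraints.

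- The *normalization* is $\sum_a\mathrm{Tr}\,Y(a)=1$.
- Each mode $r\in\{1,\dots,p\}$ may carry one *test* "$a_i=\varphi(a_j)$", where $i\ne j$ and $\varphi$ is a partial map from $\Lambda$ to $\Lambda$. We require $Y_{rr}(a)=0$ whenever $a$ fails the test.
- A *balance* $(C,I)$ consists of a symmetric integer matrix $C$ and a set $I$ of registers. It requires $\sum_{a:\,a_I=b}\langle C,Y(a)\rangle=0$ for all $b\in\Lambda^I$.

An *$\varepsilon$-solution* consists of positive semidefinite matrices violating each equation by at most $\varepsilon$. The program is *arithmetic* if every $\varphi$ is a translation $b\mapsto b+c$ with $|c|<\ell$, defined whenever $b+c\in\Lambda$.

**Theorem 4.2.** *To a marginal program one can associate a moment system, whose variables include $z=(z_1,\dots,z_p)$, with the following properties.*

(a) *Every solution $Y$ of the program yields a solution $\mu$ with $\int zz^T\,d\mu=\sum_aY(a)$.*

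(b) *Every $L\in\mathcal L_\delta$ yields an $\varepsilon$-solution $Y$ with $\varepsilon$ negligible and $L(zz^T)\approx\sum_aY(a)$.*

*There are two constructions. In both, $\kappa$ and the time needed to write down $\Pi$ are polynomial in $\ell$, $k$, $p$ and the encoding length of the balances. When $k$, $p$ and the balances are fixed, $\Pi$ has the following parameters.*

| construction | applies to | variables and terms | degree | time |
|---|---|---|---|---|
| I | all programs | $O(\ell)$ | $\le 2k+8$ | $O(\ell^2)$ |
| II | arithmetic programs | $O(1)$ | $O(\ell)$ | $(\log\ell)^{O(1)}$ |

*Proof.* Both constructions give each register a group of variables. Both contain the equation $\|z\|^2-1$. For each balance $(C,I)$, both contain the pair formed by $z^TCz$ and the variables of the registers in $I$. We define polynomials $\chi_{i,b}$ that indicate the event $a_i=b$, and put $\chi_a=\prod_i\chi_{i,a_i}$.

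*Construction I.* Take $R=1$ and $e=\lceil k/2\rceil$, so that $2D-1\ge2k+3$. Register $i$ has the variables $x_{i,b}=\chi_{i,b}$ for $b\in\Lambda$. Using auxiliary variables $s_{i,b}$, with $s_{i,-1}=0$, impose
$$x_{i,b}^2-x_{i,b},\qquad s_{i,b}-s_{i,b-1}-x_{i,b},\qquad s_{i,\ell-1}-1 .$$
For a test of mode $r$ and each $b\in\Lambda$, impose $z_rx_{j,b}(1-x_{i,\varphi(b)})$. Here $x_{i,\varphi(b)}$ means 0 if $\varphi(b)$ is undefined.

The polynomial $\sum_bx_{i,b}-1$ is null by the triangle inequality. By Lemma 3.3(b),
$$\sum_{b\ne b'}L(x_{i,b}^2x_{i,b'}^2)\approx L\Big(\big(\sum_bx_{i,b}\big)^2-\sum_bx_{i,b}\Big)\approx0 .$$
So $x_{i,b}x_{i,b'}$ is null for $b\ne b'$. If $a$ fails the test of mode $r$, then
$$z_rx_{j,a_j}x_{i,a_i}=x_{i,a_i}\cdot z_rx_{j,a_j}(1-x_{i,\varphi(a_j)})+z_rx_{j,a_j}\cdot x_{i,a_i}x_{i,\varphi(a_j)} .$$
The left side divides $z_r^2\chi_a^2$, and both summands are multiples of null polynomials. Hence $L(z_r^2\chi_a^2)\approx0$.

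*Construction II.* Take $R=\ell+6$ and $e=(k+1)\ell$. Register $i$ has one variable $x_i$, and the $\chi_{i,b}$ are the Lagrange polynomials in $x_i$ for the nodes $\Lambda$. A test $a_i=a_j+c$ of mode $r$ gives the equation $z_r(x_i-x_j-c)$.

The polynomial $W(x)=\prod_{b\in\Lambda}(x-b)$ is dense, so we make it null indirectly. For each $x=x_i$, add variables $x',y,w_1,\dots,w_6$, and put
$$(X_1,\dots,X_6)=(x+1,\ x,\ x'+1,\ x',\ \ell,\ 0),$$
$$(\alpha_1,\dots,\alpha_6)=(1,\ -1,\ \ell-1,\ 1-\ell,\ -1,\ 1).$$
For $u=1,\dots,6$, add the equation $w_u(y-X_u)$ and the pair $(w_u-1,\{x,x'\})$. Finally add the pair $(\sum_u\alpha_uw_u,\{y\})$. We call all of these the *grid constraints*.

Every random variable $x$ with values in $\Lambda$ extends to a solution of the grid constraints. Draw $x'\in\Lambda$ independently, with $\Pr[x'=b]=(1-\Pr[x=b])/(\ell-1)$. Draw $u$ uniformly and independently, and set $y=X_u$, $w_u=6$, and the other $w$'s to 0. The equations and the first six pairs are then satisfied. So is the last pair, since for every univariate $q$,
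$$\sum_u\alpha_u\,\mathbb E\,q(X_u)=\sum_{b\in\Lambda}\big(q(b+1)-q(b)\big)-q(\ell)+q(0)=0 .$$

Conversely, let $q$ be the polynomial of degree $2\ell+1$ with $q(0)=0$ and $q(x+1)-q(x)=W(x)^2$. Then $q(\ell)=0$. Parts (c), (b) and (c) of Lemma 3.3 give in turn
$$L(W(x)^2)+(\ell-1)L(W(x')^2)=\sum_u\alpha_uL(q(X_u))\approx\sum_u\alpha_uL(w_uq(X_u))\approx\sum_u\alpha_uL(w_uq(y))\approx0 .$$
So $W(x_i)$ is null. It divides both $\chi_{i,b}^2-\chi_{i,b}$ and $(x_i-b)\chi_{i,b}$, and we have $\sum_b\chi_{i,b}=1$. If $a$ fails the test of mode $r$, then $a_i-a_j-c$ is a nonzero integer, and
$$(a_i-a_j-c)\,L(z_r^2\chi_a^2)\approx L\big(z_r^2\chi_a^2(x_i-x_j-c)\big)\approx0 .$$

*Proof of (a).* For each $a$, take an orthonormal eigenbasis of $Y(a)$. For each eigenvector with positive eigenvalue, put a mass equal to the eigenvalue at the point where $z$ is that eigenvector and the register variables encode $a$. If $Y_{rr}(a)=0$, then $z_r=0$ at these points, so the test equations hold. The balances say exactly that the corresponding pairs are satisfied. Extend the measure to the auxiliary variables, by partial sums in Construction I and as above in Construction II.

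*Proof of (b).* Put $Y(a)=L(\chi_a^2zz^T)\succeq0$. We have already checked the tests. In the product
$$\sum_{a:\,a_I=b}\chi_a^2=\prod_{i\in I}\chi_{i,b_i}^2\ \prod_{i\notin I}\sum_{c\in\Lambda}\chi_{i,c}^2 ,$$
replace the factors one at a time by $\chi_{i,b_i}$ for $i\in I$, and by 1 for $i\notin I$. Each change is a sum of multiples of null polynomials, within the degree allowed by Lemma 3.3(b). Hence
$$\sum_{a:\,a_I=b}Y(a)\approx L\Big(zz^T\prod_{i\in I}\chi_{i,b_i}\Big).$$
The balances now follow from Lemma 3.3(c). The case $I=\emptyset$ gives $\sum_aY(a)\approx L(zz^T)$, and hence the normalization.

The parameters in the table are read off from the definition of $\Pi$. ∎

## 5. Time lower bounds for unconstrained POPs

The SOS bound $\sup\{\lambda: f-\lambda\text{ is SOS}\}$ is nonnegative exactly when $f$ is SOS. So the following theorem also applies to computing that bound.

**Theorem 5.1.** *There are absolute constants $s$ and $C$ such that the following hold.*

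(i) *It is EXPTIME-hard to decide whether an integer polynomial with at most $s$ terms, in at most $s$ variables, is SOS.*

(ii) *Fix $d>C$. No algorithm running in time $O(n^{d-C})$ decides whether an $n$-variate polynomial of degree at most $2d$ is SOS. This holds even for polynomials with $O_d(n)$ terms and integer coefficients of absolute value $O_d(n)$.*

(iii) *The following promise problem is EXPTIME-complete. Given $f$ with unary exponents and a rational $\varepsilon>0$, decide whether $f$ is SOS or whether $\|f-(x^{\mathscr B})^TQx^{\mathscr B}\|_1>\varepsilon$ for all $Q\succeq0$.*

### 5.1. Counter machines

A *machine* has $k$ counters with values in $\Lambda$, finitely many states including a start state $\sigma_0$, and finitely many *instructions* $\rho=(\sigma,i,\varphi,P)$. Here $\sigma$ is a state, $i$ is a counter depending only on $\sigma$, $\varphi$ is a partial map on $\Lambda$, and $P$ is a rational probability distribution on the states.

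The instruction $\rho$ is *available* in the configuration $(\sigma,a)$ if $\varphi(a_i)$ is defined. It replaces $a_i$ by $\varphi(a_i)$ and draws the next state from $P$.

A set of configurations is *closed* if each member has an available instruction whose possible outcomes all lie in the set. A configuration is *safe* if it lies in a closed set. The machine *accepts* if $(\sigma_0,0)$ is safe. In this section and the next, machines begin by resetting their counters to zero. So the safety of $(\sigma_0,a)$ does not depend on $a$.

Machines simulate alternating Turing machines that halt on all branches. An existential move is a choice of instruction, and a universal move is a random choice of the next state. Acceptance leads back to $\sigma_0$, and rejection leads to a state without instructions.

If $\ell$ is a power of two, a counter stores $\log_2\ell$ bits. Translations suffice to read and write these bits, using an absolute constant number of auxiliary counters and the usual loops for doubling and halving [Mi]. The test for zero is provided by the translation by $\ell-1$, which is available only at 0.

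**Lemma 5.2.** *There is an absolute constant $C_0$ such that, in each of the following cases, membership of a word $w$ of large length $N$ in the language is equivalent to acceptance by a machine in which only $\ell$ and the maps $\varphi$ depend on $w$.*

(a) *The language is in $\mathrm{DTIME}(2^{O(N)})$. Here $\ell=2^{N+1}$ and all maps are translations.*

(b) *The language is in $\mathrm{DTIME}(N^K)$. Here $N<\ell\le2N$ and there are $K+C_0$ counters.*

*Proof.* (a) Simulate an alternating linear-space machine [CKS]. The input is loaded into a counter by translating by the integer with binary expansion $1w$.

(b) Let $\ell$ be a power of two and $T=\ell^{K+1}$. We describe an alternating machine with $\log_2T+O(\log\log T)$ work bits. The method is a variant of the dyadic simulations in [HS, PF].

Assume that the given machine has two-way infinite tapes, that each head moves by $\pm1$ at each step, and that a final state is never left. Let $\mathrm{val}(t)$ be the 2-adic valuation of $t$. Consider three functions:

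- $\mathrm{Step}(t)$ is the transition executed at time $t$.
- $\mathrm{Bit}(h,t,i,b)$, for $2^i\mid t$ and $t>0$, is the $b$-th binary digit of the number of right moves of head $h$ in the $2^i$ steps before time $t$.
- $\mathrm{Cell}(h,t,o)$, for $|o|\le3\cdot2^{\mathrm{val}(t)}$, is the symbol at offset $o$ from head $h$ at time $t$. For $t=0$ we allow $|o|=O(T)$.

These satisfy a terminating recursion. $\mathrm{Step}(t)$ is determined by the values $\mathrm{Cell}(h,t,0)$ and, if $t>0$, by $\mathrm{Step}(t-1)$. For $i=0$, $\mathrm{Bit}$ is determined by $\mathrm{Step}(t-1)$. For $i>0$, it is obtained by adding the counts for the two halves of the interval, digit by digit. $\mathrm{Cell}(h,0,o)$ is read from the input. For $t>0$ and $|o|\le1$, $\mathrm{Cell}(h,t,o)$ is determined by $\mathrm{Step}(t-1)$ and $\mathrm{Cell}(h,t-1,o\pm1)$.

For $t>0$ and $|o|\ge2$, let $i$ be maximal with $2^i\mid t$ and $2^i<|o|$. The cell was not visited in the last $2^i$ steps. So
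$$\mathrm{Cell}(h,t,o)=\mathrm{Cell}(h,t-2^i,o+\Delta),$$
where $\Delta$ is the displacement of the head in those steps. We add $\Delta$ to $o$ in place, obtaining one digit at a time from $\mathrm{Bit}$. The new arguments are in the allowed range:

- if $i=\mathrm{val}(t)$, then $\mathrm{val}(t-2^i)>i$ and $|o+\Delta|\le4\cdot2^i$;
- otherwise $|o|\le2^{i+1}$, so $\mathrm{val}(t-2^i)=i$ and $|o+\Delta|\le3\cdot2^i$.

All but $O(1)$ digits of $o$ fit into the trailing zeros of $t$. Hence the data of one call occupy $\log_2T+O(\log\log T)$ bits. Each call returns a value from a fixed finite set. The alternating machine guesses that value and branches universally. One branch continues, and the other overwrites the caller's data and verifies the guess. So no stack is needed to evaluate $\mathrm{Step}(T-1)$, which reveals the answer.

For large $N$ the work bits fit into $K+2$ counters. A further counter points into the input. It reads $w$ through the restrictions of the identity map to the positions carrying each symbol. ∎

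### 5.2. The flow program

Given a machine and a rational $\gamma\in[0,1)$, replace each $P$ by $P^\gamma=(1-\gamma)P+\gamma\delta_{\sigma_0}$. We write the linear program for stationary flows [Ma] as a marginal program with registers $0,1,\dots,k$.

Each instruction $\rho=(\sigma,i,\varphi,P)$ gives a mode $\rho'$ with test $a_0=\varphi(a_i)$, and a mode $\rho''$ with test $a_i=a_0$. Write $y_r(a)=Y_{rr}(a)$. The balances, each of which equates an outflow with an inflow, are the following.

- **(B1)** For each $\rho$, the functions $y_{\rho''}$ and $y_{\rho'}$ have the same marginal on the registers other than $i$.
- **(B2)** For each state $\sigma$, the functions $\sum_{\rho\text{ leaving }\sigma}y_{\rho'}$ and $\sum_\rho P_\rho^\gamma(\sigma)\,y_{\rho''}$ have the same marginal on the registers $1,\dots,k$.

For $\rho$ available at $(\sigma,a)$, put $\pi(\rho,a)=y_{\rho'}(\varphi(a_i),a)$. By the tests and (B1), $y_{\rho''}$ is the image of $y_{\rho'}$ under the update of counter $i$. Then (B2) says that the flow $\pi$ is conserved at every configuration.

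**Lemma 5.3.** *For $\gamma=\frac12$, the flow program has a solution if and only if the machine accepts.*

*Proof.* Suppose the machine accepts. At each safe configuration, choose an instruction whose outcomes are safe. All $(\sigma_0,a)$ are safe, so $P^\gamma$ defines a Markov chain on the safe configurations. A stationary distribution of this chain gives a solution.

Conversely, in any solution the configurations with positive outflow form a nonempty closed set. Since $\gamma>0$, this set contains some $(\sigma_0,a)$. ∎

### 5.3. Proof of Theorem 5.1

Take a machine from Lemma 5.2, its flow program with $\gamma=\frac12$, and the penalty $\Pi$ of Theorem 4.2.

Suppose the machine rejects. Then the constraints on the $y_r(a)\ge0$ form an infeasible linear program of size $\ell^{O(1)}$. A Farkas certificate of polynomial bit length shows that it has no $\varepsilon$-solution, for some $\varepsilon=2^{-\ell^{O(1)}}$. By Theorem 4.2(b) and Corollary 3.4(a), $\Pi-\delta$ is SOS for $\delta=2^{-\ell^c}$, where $c$ depends only on the language.

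Now let $\Gamma$ be a polynomial in new variables such that $\Gamma$ takes a negative value and $\Gamma+\delta$ is SOS. We claim that

$$\Pi+\Gamma\text{ is SOS}\iff\text{the machine rejects}.\tag{1}$$

If the machine rejects, then $\Pi+\Gamma=(\Pi-\delta)+(\Gamma+\delta)$ is SOS. If it accepts, the moment system has a solution. Specialize $\Gamma$ to a negative constant. Lemma 3.2 then shows that $\Pi+\Gamma$ is not SOS.

*Part (i).* Take an EXPTIME-complete language in $\mathrm{DTIME}(2^{O(N)})$, and use Lemma 5.2(a) and Construction II. Put $\Gamma=y^{2J}(4y^2-1)$ with $J=\ell^c$. Its minimum lies in $[-4^{-J},0)$, so $\Gamma+\delta$ is SOS. The polynomial $\Pi+\Gamma$ has a bounded number of terms and variables, and it is computed in time $N^{O(1)}$. Since EXPTIME is closed under complement, (1) proves the claim.

*Part (ii).* Let $C=C_0+8$ and $K=d-C_0-5\ge4$. Take a language in $\mathrm{DTIME}(N^K)\setminus\mathrm{DTIME}(N^{K-1})$, and use Lemma 5.2(b) and Construction I. Then $\deg\Pi\le2(K+C_0+1)+8=2d$.

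It remains to find $\Gamma$ of bounded degree. Put
$$r_j=(1+y_j^2)y_{j+1}-y_j^2,\qquad\Gamma=2(y_0-1)^2+4\sum_{j=0}^{\ell-1}r_j^2-y_\ell^2 .$$
Let $\psi(y)=y^2/(1+y^2)$, $c_0=1$ and $c_{j+1}=\psi(c_j)$. Then $0<c_\ell\le2^{-2^{\ell-1}}$, and $\Gamma(c_0,\dots,c_\ell)=-c_\ell^2<0$.

Since $|\psi'|<1/\sqrt2$, we have $|y_{j+1}-c_{j+1}|\le|r_j|+|y_j-c_j|/\sqrt2$. Hence
$$S_j=2r_j^2+(y_j-c_j)^2-(y_{j+1}-c_{j+1})^2$$
is nonnegative, and it is SOS by (Q). Therefore $\Gamma+2c_\ell^2=2\sum_jS_j+(y_\ell-2c_\ell)^2$ is SOS, and $2c_\ell^2\le\delta$ for large $\ell$.

The polynomial $\Pi+\Gamma$ has $n=\Theta(N)$ variables, $O(n)$ terms and coefficients of size $O(n)$. It is computed in time $O(N^2)$. By (1), an algorithm as in (ii) would decide the language in time $O(N^2+N^{K-3})$, a contradiction.

*Part (iii).* The set $\mathscr B$ has at most exponential size. Integration over the unit cube bounds the norm of every Gram matrix of $f$ by $2^{\mathrm{poly}}$. So the ellipsoid method [GLS], minimizing the residual over positive semidefinite matrices within this bound, solves the problem in exponential time.

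For hardness we use a theorem of Fortnow and Lund [FL]: every language in EXPTIME has a public-coin interactive proof with error at most $1/3$ whose verifier uses polynomial space and exponential time.

For a given input of length $N$, such a verifier is a machine with $\ell=2$ and polynomially many counters and states. The prover chooses the instructions. Arrange that every run from $\sigma_0$ first returns to $\sigma_0$ within $T=2^{N^{O(1)}}$ steps, through an instruction $\rho_+$ on acceptance or $\rho_-$ on rejection.

Take the flow program with $\gamma=1/(10T)$. Let $G$ be the total flow through $\rho_+$ minus the total flow through $\rho_-$. Add one mode, and a balance with $I=\emptyset$ equating its total mass $S$ with $G$. Apply Construction I.

Suppose the input is in the language. Under an optimal memoryless prover, each excursion from $\sigma_0$ ends with $\rho_+$ with probability at least $\frac23-\gamma T$, and with $\rho_-$ with probability at most $\frac13$. A stationary flow therefore has $G\ge0$, and the program has a solution.

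Suppose the input is not in the language. Give reward $\pm1$ to $\rho_\pm$ and reward 0 to the other instructions. For a configuration $c$, let $V(c)\in[-1,1]$ be the supremum of the expected reward collected until the next visit to $\sigma_0$, or until no instruction is available. Then $V(\sigma_0,a)\le\frac13-\frac23+\gamma T\le-\frac15$. For every $\rho$ available at $c$,
$$V(c)\ge\mathrm{reward}(\rho)+\mathbb E\big[V(c')\,\mathbf 1\{\text{the state of }c'\text{ is not }\sigma_0\}\big],$$
where $c'$ is the next configuration.

Let $L\in\mathcal L_\delta$. Let $\pi$ be the flow of the resulting $\varepsilon$-solution and $|\pi|$ its total mass. Multiply the inequalities by $\pi$ and add them. By approximate conservation, the terms away from $\sigma_0$ cancel up to a negligible error. The inflow to $\sigma_0$ is at least $\gamma|\pi|$. So $G\le-\gamma|\pi|/5$ up to a negligible error.

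On the other hand, $G\approx S\ge0$ and $2|\pi|+S\approx1$. Hence $\gamma/10$ is negligible. This is false for a suitable $\delta=2^{-N^{O(1)}}$. For that $\delta$, the set $\mathcal L_\delta$ is empty, and $f=\Pi-\delta$ is SOS.

Finally, if the input is in the language, let $\mu$ be a solution of the moment system. For $g=(x^{\mathscr B})^TQx^{\mathscr B}$ with $Q\succeq0$, Lemma 3.2 gives
$$\delta\le\int\Phi(g-f)\,d\mu\le2^{N^{O(1)}}\|g-f\|_1 .$$
So some $\varepsilon=2^{-N^{O(1)}}$ separates the two cases. ∎

## 6. Time lower bounds for constrained POPs

The moment relaxation of order $d$ for constraints $g_j\ge0$ is *feasible* if there is a positive $L$ in degree $2d$ with $L(1)=1$ and $L(g_jq^2)\ge0$ whenever $\deg(g_jq^2)\le2d$. In the *Boolean* case, $L$ must also vanish on the multiples of $x_i^2-1$ of degree at most $2d$. Computing the value of the relaxation decides feasibility.

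**Theorem 6.1.** *Given integer polynomials $g_j$ of degree at most four, and $d$ in unary, it is EXPTIME-hard to decide whether the relaxation of order $d$ is feasible. For fixed $d>C$, no algorithm decides this in time $O(n^{d-C})$, even if the $g_j$ have $O_d(n)$ terms in total and coefficients of $O_d(\log n)$ bits. Both statements hold when the constraints include $1-x_i^2\ge0$ for all $i$, and both hold in the Boolean case.*

*Proof.* Take a machine with $k\ge2$ counters, and let $d=k+1$. We construct constraints whose relaxation of order $d$ is feasible exactly when the machine accepts.

*The constraints.* The *control symbols* are the states, symbols $\rho_1,\dots,\rho_k$ for each instruction $\rho$, and symbols $\bot_1,\dots,\bot_k,\ \iota_1,\dots,\iota_k$. Let $p$ be their number. There are $k+1$ groups of variables. Group 0 has a variable $z_c$ for each control symbol $c$. Group $i\ge1$ has a variable $x_{i,b}$ for each $b\in\Lambda\cup\{*\}$.

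Write $[c,b]_i=z_c^2x_{i,b}^2$. For $b\in\Lambda$, impose

$$[\sigma,b]_i\le[\bot_1,b]_i+\sum_\rho[\rho_1,\varphi_\rho(b)]_i,\tag{C1}$$
$$[\rho_i,b]_i\le[\rho_{i+1},b]_i,\tag{C2}$$
$$2[\bot_i,b]_i\le[\bot_{i+1},b]_i,\tag{C3}$$
$$[\iota_i,*]_i\le[\iota_{i+1},0]_i,\tag{C4}$$
$$x_{i,*}^2\ge\eta,\qquad z_{\iota_1}^2\ge\eta.\tag{C5}$$

In (C1), $i$ is the counter used by the state $\sigma$, and $\rho$ runs over the instructions leaving $\sigma$ that are available at $b$. Elsewhere $i$ runs from 1 to $k$. We put $\bot_{k+1}=\bot_1$ and $\iota_{k+1}=\sigma_0$. For $i=k$, (C2) is imposed with $\rho_{k+1}$ replaced by each possible next state of $\rho$. The number $\eta>0$ is chosen below.

*Feasibility implies acceptance.* Put $\beta(c,a)=L(z_c^2\prod_ix_{i,a_i}^2)\ge0$. Multiplying the constraints by squares of monomials gives the corresponding inequalities for $\beta$. By (C5), $\beta(\iota_1,*,\dots,*)\ge\eta^d$. By (C4), $\beta(\sigma_0,0)>0$. By (C3), $\beta(\bot_1,a)=0$ for $a\in\Lambda^k$. Now (C1) and (C2) show that the configurations with $\beta>0$ form a closed set.

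*Acceptance implies feasibility.* Define $\beta(c,a)$ for $a\in(\Lambda\cup\{*\})^k$ as follows.

- Always $\beta(\iota_i,a)=1$.
- If $a$ contains $*$, then $\beta(\sigma,a)=\beta(\rho_i,a)=1$ and $\beta(\bot_i,a)=2^{k-j}$. Here $j\ge0$ is least with $a_{i+j}=*$, the indices being cyclic.
- If $a\in\Lambda^k$, then $\beta(\bot_i,a)=0$, and $\beta(\sigma,a)\in\{0,1\}$ indicates that $(\sigma,a)$ is safe. The value $\beta(\rho_i,a)\in\{0,1\}$ indicates that $(\sigma',a)$ is safe for every possible next state $\sigma'$ of $\rho$.

These values satisfy the inequalities corresponding to (C1)–(C4). Let $L_1$ take the value $\beta(c,a)$ on $z_c^2\prod_ix_{i,a_i}^2$, and 0 on all other monomials. We will add a small multiple of $L_1$ to an actual measure.

For each constraint in (C1)–(C4), draw arrows labelled $i$ from the control symbol on its left to those on its right. Every directed cycle uses every label. So for each $i\ge1$, there are numbers $\zeta_c\in\{8^{-1},\dots,8^{-p}\}$ that increase along all arrows not labelled $i$.

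Let $B_i$ be the box on which group $i$ vanishes, the other $x$-variables lie in $[\frac14,\frac12]$, and $z_c\in[\zeta_c/2,\zeta_c]$. On $B_i$, the constraints labelled $i$ read $0\le0$. Any other constraint in (C1)–(C4), with left symbol $c$, has left side at most $\zeta_c^2/2$ and right side at least $\zeta_c^2$. Let $B_0$ be the box on which $z=0$ and all $x$-variables lie in $[\frac14,\frac12]$. Let $L_0$ be integration against the average of the uniform probability measures on $B_0,\dots,B_k$.

Let $g$ be 1, or $x_{i,*}^2$, or $z_{\iota_1}^2$, or the right side minus the left side of one of (C1)–(C4). Let $S$ be the set of groups that $g$ involves, so that $\deg g=2|S|$. Then $g=0$ on $B_i$ for $i\in S$, and $g\ge2^{-O(p)}$ on $B_i$ for $i\notin S$.

Let $\deg q\le d-|S|$. Call a monomial *complete* if it is a product of one variable from each group outside $S$. Let $q'$ be $q$ with its complete monomials removed. Every monomial of $q'$ misses some group $i\notin S$, and so it survives restriction to $B_i$. Expanding in Legendre polynomials on each box gives

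$$L_0(gq^2)\ge\|q'\|^2/H,\qquad H=(2^pdn)^{O(d)},\tag{2}$$

where $\|\cdot\|$ is the Euclidean norm of the coefficients. We take $H$ to be an integer, large enough that also $L_0(gq^2)$ and $|L_1(gq^2)|$ are at most $H\|q\|^2$.

If $m$ is complete and $m'\ne m$ is another monomial of $q$, then $mm'$ is not a square. Hence
$$L_1(gq^2)=L_1(gq'^2)+\sum_{m\text{ complete}}q_m^2\,L_1(gm^2).$$
Put $\varepsilon=1/(2H^2)$ and $L=L_0+\varepsilon L_1$. Then $L(1)=1$, and

$$L(gq^2)\ge\frac{\|q'\|^2}{2H}+\varepsilon\sum_{m\text{ complete}}q_m^2\,L_1(gm^2).\tag{3}$$

By the choice of $\beta$, every $L_1(gm^2)$ is nonnegative. It is at least 1 if $g=x_{i,*}^2$ or $g=z_{\iota_1}^2$, so in these cases $L(gq^2)\ge\varepsilon\|q\|^2$. Since $L(q^2)\le2H\|q\|^2$, the choice $\eta=1/(4H^3)$ makes $L$ feasible for (C1)–(C5).

The argument allows an extra weight. Suppose $w$ has degree $2j>0$, satisfies $w\ge\frac12$ on $[0,\frac12]^n$, and has $\|w\|_1\le(4d^2+1)^d$. If $\deg q\le d-|S|-j$, then $q=q'$. Enlarging $H$ within the same bound, we obtain (2) and (3) with $gw$ in place of $g$. Thus

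$$L(gwq^2)\ge0\quad\text{whenever }\deg(gwq^2)\le2d,\tag{4}$$

for $g=1$ and for every constraint $g\ge0$ in (C1)–(C5). Taking $w=1-\xi^2$ for each variable $\xi$ gives the box constraints.

*The Boolean case.* We use the symmetrization behind Grigoriev's knapsack bound [Gr]. In (C1)–(C5), replace each variable $\xi$ by the sum of its own $2d$ variables with values $\pm1$. A feasible Boolean functional restricts to a feasible functional for (C1)–(C5).

For the converse we use Blekherman's decomposition; see [LPWY, Appendix B] and [FM]. It provides polynomials $h$ on $\{\pm1\}^{2d}$ with two properties.

- Every polynomial of degree $r\le d$ agrees on the cube with a sum $\sum_hh\,q_h(\xi)$ in which $\deg q_h\le r-\deg h$.
- The average of $hh'$ over the points with coordinate sum $\xi$ is 0 if $h\ne h'$. If $h=h'$, it is $w_h(\xi)=\prod_{0\le j<\deg h}\big((2d-2j)^2-\xi^2\big)$.

Taking products gives the same statements for all the variables $\xi$ together.

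For $P$ of degree at most $2d$, let $\Psi(P)$ be its average given all the sums $\xi$. This is a uniquely determined polynomial in the $\xi$ of degree at most $2d$, because each $\xi$ takes $2d+1$ values. The map $\Psi$ kills multiples of the Boolean equations, and $\Psi(gP^2)=\sum_hg\,w_hq_h^2$. Every nonconstant $w_h$ is an admissible weight in (4). Hence $L\circ\Psi$ is feasible.

*Conclusion.* Alternating polynomial space is simulated with $\ell=2$ and polynomially many counters and states. Then $\eta$ has polynomially many bits, which gives EXPTIME-hardness. For fixed $d$, take the machines of Lemma 5.2(b) with $K=d-1-C_0$. Then $n=\Theta(N)$, there are $O(n)$ terms, and $\eta=n^{-O(1)}$. The time hierarchy theorem applies as before. ∎

## 7. Lower bounds on the size of SDPs and of blocks

### 7.1. Semidefinite lifts

A *lift of order $m$* of a set $\mathcal K$ is a description $\mathcal K=\{f:\exists u,\ \mathcal M(f,u)\succeq0\}$, where $\mathcal M$ is an affine map to real symmetric $m\times m$ matrices. Linear equations may be added at no cost. For a block SDP, $m$ is the sum of the block sizes. Gram matrices give a lift of order $\binom{n+d}{d}$ of every $\Sigma(\mathscr A)$ with $\mathscr A\subseteq\mathbb N^n_{2d}$.

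**Theorem 7.1.**

(i) *Fix $d\ge6$. For all large $n$ there is $\mathscr A\subseteq\mathbb N^n_{2d}$ with $|\mathscr A|=O(n)$ such that every lift of $\Sigma(\mathscr A)$ has order $\Omega(n^{d-5})$.*

(ii) *For every $k$ there is $s_k$ with the following property. For all large $d$ there is $\mathscr A\subseteq\mathbb N^{s_k}_{2d}$ with $|\mathscr A|\le s_k$ such that every lift of $\Sigma(\mathscr A)$ has order $\Omega(d^k)$.*

We use Sturm's error bound [St] in the following form. Let $\mathcal V$ be an affine space of symmetric $m\times m$ matrices whose set $\mathcal V_+$ of positive semidefinite elements is nonempty. On every bounded set of positive semidefinite matrices $X$,
$$\mathrm{dist}(X,\mathcal V_+)=O\big(\mathrm{dist}(X,\mathcal V)^{2^{-m}}\big).$$

**Lemma 7.2.** *Let $T\subseteq\mathbb R^2$ be a compact convex set on which $\xi_2\ge\xi_1^{2^N}$. Suppose that for each $\theta\in[0,1]$ it contains a point $(\theta,\theta^{2^N})/c_\theta$ with $N\le c_\theta\le2N$. Let $\mathcal K$ be a set of affine functions nonnegative on $T$ that contains all those positive on $T$. Then every lift of $\mathcal K$ has order at least $N$.*

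*Proof.* We begin with the factorization argument of [GPT]. Take a lift $\mathcal M$ of order $m$. By passing to a face of the semidefinite cone and to an affine subspace, we may assume that it is strictly feasible.

For $\xi\in T$, the infimum of $\lambda(\xi)$ over $\lambda\in\mathcal K$ is 0. By strong duality, there is $X_\xi\succeq0$ with $\lambda(\xi)=\langle X_\xi,\mathcal M(\lambda,u)\rangle$ on the whole subspace. For each $\lambda\in\mathcal K$, choose a feasible matrix $B_\lambda=\mathcal M(\lambda,u)$. Restrict all matrices to the sum of the ranges of the $B_\lambda$, and put
$$\mathcal S=\{X\succeq0:\ \text{there is }\xi\in\mathbb R^2\text{ with }\langle X,B_\lambda\rangle=\lambda(\xi)\text{ for all }\lambda\in\mathcal K\}.$$

This is an affine section of a semidefinite cone of order at most $m$. The point $\xi$ is an affine function of $X$, and this function maps $\mathcal S$ onto $T$. Some finite sum of the $B_\lambda$ is positive definite, so $\mathcal S$ is compact.

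Apply Sturm's bound to the equations of $\mathcal S$ together with $\xi_2=0$. The solution set is nonempty, and $\xi_1=0$ on it. Hence $|\xi_1|=O(\xi_2^{2^{-m}})$ on $T$. Letting $\theta\to0$ gives $m\ge N$. ∎

*Proof of Theorem 7.1.* Consider the following deterministic machine, which counts through $\Lambda^k$. State $\sigma_0$ leads to $\sigma_1$. In state $\sigma_i$, if $a_i<\ell-1$, add 1 to $a_i$ and go to $\sigma_1$. Otherwise subtract $\ell-1$ from $a_i$ and go to $\sigma_{i+1}$, where $\sigma_{k+1}=\sigma_0$.

Every run reaches $(\sigma_0,0)$. So there is exactly one cycle of configurations, and it passes through $\sigma_0$ once. In the flow program with $\gamma=0$, this cycle consists of $N\ge\ell^k$ pairs $(r,a)$ of a mode and a register vector. Every conserved flow is constant on these pairs and zero elsewhere.

Now give each mode $r$ a twin $r^+$ with the same test. Let $X_r(a)$ be the $2\times2$ submatrix of $Y(a)$ indexed by $r,r^+$. Keep the balances (B1) and (B2), which concern the $(1,1)$ entries. For each of them, except (B2) at $\sigma_0$, add a copy that uses the $(1,2)$ entries in the outflow and the $(2,2)$ entries in the inflow. The resulting program is arithmetic and has $k+1$ registers.

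Take a solution, and let $X_1,\dots,X_N$ be the matrices along the cycle, starting from $\sigma_0$. Off the cycle the $(1,1)$ entries vanish, and hence so do the $(1,2)$ entries. All $(1,1)$ entries are at most 1. Therefore
$$(X_j)_{22}\ge(X_j)_{12}^2\quad(j\le N),\qquad(X_{j+1})_{12}\ge(X_j)_{22}\quad(j<N).$$
Let $r$ and $r'$ be the modes of $X_1$ and $X_N$, and put
$$\xi_1=\sum_aX_r(a)_{12}=(X_1)_{12},\qquad\xi_2=\sum_aX_{r'}(a)_{22}\ge(X_N)_{22}.$$
Then $\xi_2\ge\xi_1^{2^N}$.

Conversely, let $\theta\in[0,1]$ and $\theta_j=\theta^{2^{j-1}}$. The matrices $X_j=(1,\theta_j)^T(1,\theta_j)/c_\theta$, with $c_\theta=\sum_j(1+\theta_j^2)$, give a solution. So the set $T$ of all points $(\xi_1,\xi_2)$ arising from solutions satisfies the hypotheses of Lemma 7.2.

Let $\mathscr A$ consist of the support of $\Pi$ and the exponents of $1$, $z_rz_{r^+}$ and $z_{r'^+}^2$. Let $\mathcal K$ be the set of affine functions $\lambda$ such that
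$$\lambda(z_rz_{r^+},z_{r'^+}^2)+M\Pi\in\Sigma(\mathscr A)\quad\text{for some }M\in\mathbb R .$$
Increasing $M$ preserves this condition. By Lemma 3.2 and Theorem 4.2(a), every $\lambda\in\mathcal K$ is nonnegative on $T$.

By compactness, $\varepsilon$-solutions approach the solution set as $\varepsilon\to0$. So Theorem 4.2(b) and Corollary 3.4(b) show that $\mathcal K$ contains every $\lambda$ that is positive on $T$.

A lift of $\Sigma(\mathscr A)$ gives a lift of $\mathcal K$ of the same order, and this order is therefore at least $\ell^k$. For (i), use Construction I with $k=d-5$ and $\ell=\Theta(n)$. For (ii), use Construction II with $\ell=\Theta(d)$. ∎

### 7.2. Blocks of monomials

A Gram matrix that is a sum of positive semidefinite blocks of size at most $K$, overlapping or not, yields a sum of squares of polynomials with at most $K$ terms each. So the next theorem applies to TSSOS, to its chordal variants, and to any other choice of monomial blocks.

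**Theorem 7.3.**

(i) *Fix $d\ge5$. For all large $n$ there is an $n$-variate SOS polynomial of degree at most $2d$, with $O(n^2)$ terms, such that every decomposition $\sum_iq_i^2$ of it has some $|q_i|=\Omega(n^{d-4})$.*

(ii) *There is an absolute constant $s'$ such that, for every $K$, some SOS polynomial with at most $s'$ terms is not a sum of squares of polynomials with at most $K$ terms.*

**Lemma 7.4.** *Consider a moment system with a solution $\mu$ and a variable $z$ that occurs in no pair. Put $\theta=\int z^2\,d\mu$, and suppose that $L(z^2)\le\theta$ on $\mathcal L_\delta$ up to a negligible error. Let $P_0,P_1\in Z$ differ only in the coordinate $z$, which is 0 at $P_0$ and 1 at $P_1$. Suppose that every polynomial in $(x,\bar x)$ of degree at most $D+1$ with at most $K$ terms that vanishes on the support of $\mu$ also vanishes at $P_0$.*

*Then for suitable $\varepsilon,M>0$, the polynomial $f=\theta+\varepsilon-z^2+M\Pi$ is SOS, and every decomposition $f=\sum_iq_i^2$ has some $|q_i|>K/\bar h$.*

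*Proof.* There are finitely many supports of the given degree and size. So there is $\tau>0$ such that $\tau q(P_0)^2\le\int q^2\,d\mu$ for all $q$ with such a support. The signed measure $\nu=\mu+\tau(\delta_{P_1}-\delta_{P_0})$ annihilates $E$ and is nonnegative on these squares.

Take $\varepsilon=\tau/2$, and choose $M$ by Corollary 3.4(b). Then $\int(\theta+\varepsilon-z^2)\,d\nu=-\tau/2<0$. By Lemma 3.2, some $\tilde q_i$ has more than $K$ terms. ∎

*Proof of Theorem 7.3.* (i) Let $k=d-4$, $R=1$ and $e=\lceil k/2\rceil$, so that $D+1\le d$. Use the variables $z$ and $x_{i,b}$, for $1\le i\le k$ and $1\le b<\ell$. The equations are
$$x_{i,b}^2-x_{i,b},\qquad x_{i,b}x_{i,b'}\ \ (b\ne b'),\qquad z^2-z,\qquad zx_{i,b}.$$
For each $(i,b)$, take the pair formed by $\ell x_{i,b}-1$ and all variables $x_{i',b'}$ with $i'\ne i$. The penalty has $O(\ell)$ variables and $O(\ell^2)$ terms.

Put $\chi=\prod_i(1-\sum_bx_{i,b})$. We have $1-\sum_bx_{i,b}=\frac1\ell-\frac1\ell\sum_b(\ell x_{i,b}-1)$. Applying Lemma 3.3(c) to one factor at a time gives $L(\chi)\approx\ell^{-k}$. By Lemma 3.3(b),
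$$0\le L((\chi-z)^2)\approx L(\chi)-L(z^2).$$

Encode $a\in\Lambda^k$ by $x_{i,b}=\mathbf 1\{a_i=b\}$. Let $\mu$ be uniform on these points, with $z=\mathbf 1\{a=0\}$. It is a solution with $\theta=\ell^{-k}$. Let $P_0$ and $P_1$ be the points with $a=0$ and $z=0,1$.

Suppose $q$ has degree at most $d$ and vanishes on the support of $\mu$, but not at $P_0$. Substitute $z=0$, $\bar z=1$ and $\bar x_{i,b}=1-x_{i,b}$. This multiplies the number of terms by at most $2^d$. As a function on $\Lambda^k$, the result is a nonzero multiple of $\chi$.

On $\Lambda^k$, every monomial either vanishes or equals one of the $\ell^k$ products having at most one factor from each register. These products are linearly independent, and all of them occur in $\chi$. So $|q|\ge2^{-d}\ell^k$. Apply Lemma 7.4 with $\bar h=2$ and $\ell=\Theta(n)$.

(ii) Take the grid constraints for one variable $x$, with $R=\ell+6$ and $e=2\ell$. Add a variable $z$ and the equation $z(2x-1)$. The penalty has a bounded number of terms. Since $W(x)$ is null,
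$$W(\tfrac12)\,L(z^2)\approx L(z^2W(x))\approx0 .$$

Let $\mu$ be the solution constructed in Section 4 from the uniform distribution of $x$, with $z=0$. Its support contains $\ell$ points with $x'=0$ and $w_6=6$. They differ only in $(x,\bar x)$, which lies on the circle $x^2+\bar x^2=R^2$. Let $P_0$ and $P_1$ be the analogous points with $x=\frac12$ and $z=0,1$.

By [KPT], a bivariate polynomial with $t$ terms either vanishes identically on a circle or has $O(t^3)$ zeros on it. So for large $\ell$, every polynomial with at most $6K$ terms that vanishes on the support of $\mu$ also vanishes at $P_0$. Apply Lemma 7.4 with $\bar h=6$. ∎

## 8. Conclusions

A small number of terms does not by itself make an SOS relaxation cheap. In fixed degree, the worst-case running time, SDP order and block size are each at least the order of the dense Gram matrix divided by a power of $n$ that does not depend on the degree. In unbounded degree, a constant number of terms already gives an EXPTIME-hard problem. The savings observed for TSSOS must therefore come from further structure in the instances, and identifying that structure is a natural next step.

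Three questions remain open here. We have not tried to minimize the constants $s$ and $C$. We do not know whether exact SOS testing, without a tolerance, lies in EXPTIME. Finally, Theorem 7.1 bounds the total order of an arbitrary lift, while Theorem 7.3 bounds the largest block of monomials. They do not decide whether the largest block of an arbitrary lift of $\Sigma(\mathscr A)$ can be bounded in terms of $|\mathscr A|$.
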